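\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\pf}{\noindent\textbf{Proof:\ }}
\newcommand{\pbox}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Nazarov's uncertainty principle for orthonormal systems]{Nazarov's uncertainty principle for orthonormal systems in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We bound every eigenvalue of the Fourier concentration operator of two arbitrary sets $S,\Sigma\subset\R^d$ of finite measure, $d\ge2$, by showing that
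$1-\lambda_j\ge\exp(-C_d(|S||\Sigma|)^{1/2}j^{1/d-1/2})$.
This is a version of Nazarov's uncertainty principle for orthonormal systems, with a constant that improves with the size of the system. It implies that the order $(|S||\Sigma|)^{1/d}$ conjectured by Jaming for $-\log(1-\lambda_1)$ is correct in the plane, and that in every dimension it is the exact worst-case order of the $\ell^q$ mean over the spectrum, for $1\le q<2d/(d-2)$. For the first eigenvalue in dimension $d\ge3$ we reach the exponent $1/2$, and the conjecture remains open there. The proof combines a change of weight that flattens a reproducing kernel with a large sieve inequality for rows and columns. We conclude with an application to holes of determinantal point processes.
\end{abstract}
\maketitle

\noindent\textbf{MSC2020:} 42B10, 47B06, 46E22, 60G55\\
\noindent\textbf{Keywords:} uncertainty principles, annihilating pairs, concentration operators, orthonormal systems, large sieve, determinantal point processes

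\section{Introduction}

Let $S,\Sigma\subset\R^d$ be sets of finite Lebesgue measure and put $K:=|S||\Sigma|$. Write $P_S$ for multiplication by $\chi_S$, and $Q_\Sigma$ for the Fourier multiplier with symbol $\chi_\Sigma$. If $\lambda_1\ge\lambda_2\ge\dots$ are the eigenvalues of the \emph{concentration operator} $P_SQ_\Sigma P_S$, we set
\[
\gamma_j=\gamma_j(S,\Sigma):=\log\frac1{1-\lambda_j}.
\]
These numbers govern the uncertainty principle for orthonormal systems $f_1,\dots,f_j$ in $L^2(\R^d)$, through the elementary inequality
\begin{equation}\label{eq:ons}
\frac1j\sum_{i=1}^j\left(\int_{\R^d\setminus S}|f_i|^2+\int_{\R^d\setminus\Sigma}|\widehat{f_i}|^2\right)\ \ge\ \frac16\,e^{-\gamma_{\lceil j/2\rceil}}.
\end{equation}

Our aim is to bound $\gamma_j$ in terms of $d$, $j$ and $K$ alone. For $j\ge2K$ this is easy: the eigenvalues sum to $K$, so that $\gamma_j\le\log2$. Estimates of this kind underlie the uncertainty principle of Donoho and Stark \cite{DS} and its extension to orthonormal systems by Malinnikova \cite{Mal}. They give no information when $j\le K$.

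At the other end of the spectrum, the finiteness of $\gamma_1$ is the theorem of Benedicks \cite{Ben} and Amrein and Berthier \cite{AB}. Nazarov \cite{Naz} proved the optimal bound $\gamma_1\le CK$ on the line. Jaming \cite{Jam}, using the Tur\'an lemma of Fontes-Merz \cite{FM}, extended the bound $\gamma_1\le C_dK$ to $\R^d$ and improved it when one of the sets has small mean width. The example of balls led him to expect that
\begin{equation}\label{eq:conj}
\gamma_1\le C_dK^{1/d}
\end{equation}
for all pairs of sets, and we refer to \eqref{eq:conj} as \emph{Jaming's conjecture}. Much is known about the eigenvalues when the sets have regular boundaries \cite{IM,MRS,KDL} or are intervals \cite{Kul}. On the line, Abreu and Speckbacher \cite{AS} recently showed that if $\Sigma$ is an interval, then an interval $S$ maximizes $\lambda_1$ among sets of given measure. For two arbitrary sets and $j\le K$, however, the best bound that we know of in the literature is $\gamma_j\le\gamma_1\le C_dK$.

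We will prove that, for all $d\ge2$, all $j\ge1$ and all pairs of sets,
\begin{equation}\label{eq:main}
\gamma_1+\dots+\gamma_j\ \le\ C_d\,K^{\frac12}\,j^{\frac12+\frac1d},
\qquad\text{and hence}\qquad
\gamma_j\le C_d\,K^{\frac1d}\left(\frac Kj\right)^{\frac12-\frac1d}.
\end{equation}
For $d=2$ this is \eqref{eq:conj}. For $d\ge3$ it is an estimate of Cwikel type \cite{Cw}: the operator $\log(I-P_SQ_\Sigma P_S)$ has norm $O(\|\chi_S\|_2\|\chi_\Sigma\|_2)$ in the weak Schatten class of exponent $2d/(d-2)$. In particular, \emph{at most $C_dKs^{-2d/(d-2)}$ of the numbers $\gamma_j$ can exceed $sK^{1/d}$}. It follows that \eqref{eq:conj} holds in the $\ell^q$ mean,
\begin{equation}\label{eq:moments}
\Big(\frac1K\sum_{j\ge1}\gamma_j^q\Big)^{1/q}\le C_{d,q}\,K^{1/d},\qquad K\ge1,\quad 1\le q<\frac{2d}{d-2},
\end{equation}
and cubes show that the order in \eqref{eq:moments} is optimal. We do not prove \eqref{eq:conj} itself for $d\ge3$, where \eqref{eq:main} gives only $\gamma_1\le C_dK^{1/2}$.

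The exponent $1/d$ is easy to see for Cartesian products $S=\prod S_i$ and $\Sigma=\prod\Sigma_i$. In that case $\lambda_1$ is the product of the one-dimensional first eigenvalues, and it suffices to apply Nazarov's theorem to the factor for which $|S_i||\Sigma_i|$ is smallest. The sections of a general set have many different sizes, and no single direction is good for all of them.

Our proof of \eqref{eq:main} works with the partial Fourier transform $g(x,\eta)$, $x\in\R$, $\eta\in\R^{d-1}$, whose rows see the sections of $S$ and whose columns see the sections of $\Sigma$. Meshulam \cite{Mes} used such a mixed representation to count supports on finite abelian groups. We split $\Sigma$ into layers according to the size of its sections, and write $\gamma_1+\dots+\gamma_j$ as a telescoping sum of logarithms of Gram determinants, with one term for each layer. To bound a term we count the dimensions in which the layer is expensive. The count rests on the following fact. Given $X,Y\subset\R$, there is a weight $0\le w\le1$, which vanishes on $X$ and equals $1$ outside a set of measure at most $2|X|$, such that
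\begin{equation}\label{eq:flat}
w(x)|\psi(x)|^2\le2|Y|\int_\R w|\psi|^2,\qquad x\in\R,
\end{equation}
whenever $\psi$ has spectrum in $Y$. Thus the weighted space has a reproducing kernel whose diagonal is at most twice the original one. This keeps Nazarov's exponential constant out of the dimension count.

The paper is organized as follows. Section~\ref{sec:prel} fixes the notation and states Nazarov's theorem. The weights in \eqref{eq:flat} are constructed in Section~\ref{sec:weights}, and \eqref{eq:main} and \eqref{eq:ons} are proved in Section~\ref{sec:main}. Section~\ref{sec:opt} treats the optimal bound \eqref{eq:moments}, determinantal point processes, and the obstacle to \eqref{eq:conj}. Two computations are deferred to the Appendix.

\section{Preliminaries}\label{sec:prel}

The Fourier transform is normalized by $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, so that it is unitary on $L^2$. All sets are measurable. The letters $C_d$ and $c_d$ denote positive constants that depend only on $d$ and may change from line to line.

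\subsection{Concentration Operators}

The operator $Q_\Sigma P_S$ has Hilbert--Schmidt norm $K^{1/2}$. Hence $M:=P_SQ_\Sigma P_S$ is a positive operator on $L^2(S)$ with trace $\sum_j\lambda_j=K$. We repeat eigenvalues according to multiplicity, adding zeros if necessary. No nonzero $f\in L^2(\R^d)$ is supported in $S$ with $\widehat f$ supported in $\Sigma$ \cite{AB,Ben}, and therefore $\lambda_1<1$. For $v>0$ define the counting functions
\[
N(S,\Sigma;v):=\#\{j:\gamma_j(S,\Sigma)>v\},\qquad
\cN_d(k,v):=\sup_{S,\Sigma\subset\R^d,\ |S||\Sigma|\le k}N(S,\Sigma;v).
\]
If $\gamma_j>v$, then $\lambda_j>1-e^{-v}\ge\frac12\min(1,v)$. The value of the trace thus gives
\begin{equation}\label{eq:trace}
\cN_d(k,v)\le2k\max(1,1/v).
\end{equation}

Let $\Pi$ be the spectral projection of $M$ onto the $N(S,\Sigma;v)$ eigenfunctions with $\gamma_j>v$. On the kernel of $\Pi$ we have $M\le(e^v-1)(I-M)$. Since $\Pi$ commutes with $I-M\ge0$, it follows that
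\begin{equation}\label{eq:split}
\int_\Sigma\big|\widehat f-\widehat{\Pi f}\big|^2\le(e^v-1)\int_{\R^d\setminus\Sigma}|\widehat f|^2,\qquad f\in L^2(S).
\end{equation}

\subsection{Nazarov's Inequality on the Line}

For $Y\subset\R$ of finite measure, the \emph{Paley--Wiener space} $PW(Y)$ is the range of $Q_Y$. Its elements are continuous, and every orthonormal basis $\{e_i\}$ of $PW(Y)$ satisfies
\begin{equation}\label{eq:diag}
\sum_i|e_i(x)|^2=|Y|,\qquad x\in\R.
\end{equation}

\begin{theorem}[Nazarov \cite{Naz}]
There is an absolute constant $C\ge1$ such that, for all $X,Y\subset\R$ of finite measure and all $f\in L^2(\R)$,
\[
\|f\|^2\le Ce^{C|X||Y|}\left(\int_{\R\setminus X}|f|^2+\int_{\R\setminus Y}|\widehat f|^2\right).
\]
\end{theorem}

If $|X||Y|\le1/2$, then $\gamma_1(X,Y)\le2\lambda_1\le2|X||Y|$. Together with the theorem, this gives an absolute constant $A\ge1$, fixed from now on, such that
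\begin{equation}\label{eq:naz}
\gamma_1(X,Y)\le A|X||Y|,\qquad\text{equivalently,}\qquad
\|\psi\|^2\le e^{A|X||Y|}\int_{\R\setminus X}|\psi|^2,\quad\psi\in PW(Y).
\end{equation}

\section{Double Orthogonality and Flat Weights}\label{sec:weights}

Fix $Y\subset\R$ with $0<|Y|<\infty$. We call a measurable weight $0\le w\le1$ \emph{admissible} if $Z_w:=\{w<1\}$ has finite measure. By \eqref{eq:naz}, the norm $\|\psi\|_w:=\|\sqrt w\,\psi\|$ then satisfies
\begin{equation}\label{eq:equiv}
\|\psi\|_w^2\le\|\psi\|^2\le e^{A|Z_w||Y|}\|\psi\|_w^2,\qquad\psi\in PW(Y).
\end{equation}
With this norm $PW(Y)$ is again a reproducing kernel Hilbert space. We denote its kernel by $k_w$, and the diagonal by
\[
\kappa_w(x):=k_w(x,x)=\sup_{0\ne\psi\in PW(Y)}\frac{|\psi(x)|^2}{\|\psi\|_w^2}.
\]
Decreasing $w$ increases $\kappa_w$. In particular $\kappa_w\ge|Y|$. The total excess can be computed with a doubly orthogonal basis, in the manner of Slepian and Pollak \cite{SP}.

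\begin{lemma}\label{lem:excess}
If $w$ is admissible, then
\begin{equation}\label{eq:excess}
\int_\R w\,(\kappa_w-|Y|)=|Y|\int_\R(1-w),
\qquad\text{and}\qquad
\int_{Z_w}w\,\kappa_w\le|Y||Z_w|.
\end{equation}
\end{lemma}

\pf By \eqref{eq:diag}, the positive operator $\psi\mapsto Q_Y((1-w)\psi)$ on $PW(Y)$ has trace $|Y|\int(1-w)<\infty$. Let $\{e_i\}$ be an orthonormal basis of eigenfunctions, with eigenvalues $\tau_i$. Then
\[
\int_\R w\,e_i\overline{e_l}=(1-\tau_i)\delta_{il},
\]
and $\tau_i<1$ by \eqref{eq:equiv}. Hence $\kappa_w=\sum_i(1-\tau_i)^{-1}|e_i|^2$, and
\[
\int_\R w\,(\kappa_w-|Y|)=\sum_i\frac{\tau_i}{1-\tau_i}\int_\R w|e_i|^2=\sum_i\tau_i=|Y|\int_\R(1-w).
\]
The integrand on the left is nonnegative. Restricting it to $Z_w$ and adding $|Y|\int_{Z_w}w$ to both sides gives the second assertion. \pbox

The next result is a continuous counterpart of the reweighting of matrix rows with large leverage scores due to Cohen, Lee, Musco, Musco, Peng and Sidford \cite{CLM}.

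\begin{proposition}\label{prop:flat}
For every $X\subset\R$ of finite measure there is an admissible weight $w$ such that
\[
w=0\ \text{ on }X,\qquad|Z_w|\le2|X|,\qquad w\,\kappa_w\le2|Y|\ \text{ on }\R.
\]
\end{proposition}

\pf Define
\[
w_0:=\chi_{\R\setminus X},\qquad w_{n+1}:=\chi_{\R\setminus X}\min\left(1,\frac{2|Y|}{\kappa_{w_n}}\right),
\]
and write $Z_n=Z_{w_n}\supset X$. Suppose that $w_n$ is admissible. On $Z_{n+1}\setminus Z_n$ we have $w_n=1$ and $\kappa_{w_n}>2|Y|$, so this set has finite measure by the identity in \eqref{eq:excess}. Thus all $w_n$ are admissible. Since $w_1\le w_0$ and the recursion preserves order, $w_{n+1}\le w_n$ for all $n$.

On $Z_{n+1}\setminus X$ we have $w_{n+1}\kappa_{w_{n+1}}\ge w_{n+1}\kappa_{w_n}=2|Y|$. The inequality in \eqref{eq:excess} now gives
\[
2|Y|\,\big(|Z_{n+1}|-|X|\big)\le|Y||Z_{n+1}|,
\]
that is, $|Z_{n+1}|\le2|X|$.

Let $w:=\lim_nw_n$. Then $w=0$ on $X$, and $Z_w$ is the increasing union of the sets $Z_n$, so $|Z_w|\le2|X|$. Finally, for $\psi\in PW(Y)$ and $x\in\R$,
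\[
w(x)|\psi(x)|^2\le w_{n+1}(x)\kappa_{w_n}(x)\|\psi\|_{w_n}^2\le2|Y|\,\|\psi\|_{w_n}^2.
\]
Letting $n\to\infty$ yields \eqref{eq:flat}, which is the bound $w\kappa_w\le2|Y|$. \pbox

By \eqref{eq:equiv}, the space $\sqrt w\,PW(Y)$ is closed in $L^2(\R)$. The orthogonal projection onto it has the kernel $q(x,x')=\sqrt{w(x)w(x')}\,k_w(x,x')$, and for the weight of Proposition~\ref{prop:flat}
\begin{equation}\label{eq:kernel}
\int_\R|q(x,x')|^2dx'=w(x)\kappa_w(x)\le2|Y|,\qquad x\in\R.
\end{equation}

\section{Eigenvalue Estimates}\label{sec:main}

Throughout this section $d\ge2$. We write points as $(x,y)\in\R\times\R^{d-1}$ and frequencies as $(\xi,\eta)\in\R\times\R^{d-1}$. For a function $G(x,\eta)$, we call $G(x,\cdot)$ a \emph{row} and $G(\cdot,\eta)$ a \emph{column}.

\subsection{A large sieve inequality for rows and columns}

The following lemma needs a pointwise bound for the columns, but only a dimension bound for the rows.

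\begin{lemma}\label{lem:sieve}
Let $\Delta\subset\R^{d-1}$. Let $\cQ$ act on $L^2(\R\times\Delta)$ by applying to the column at $\eta$ an orthogonal projection with kernel $q_\eta$, where $q_\eta(x,x')$ is jointly measurable and
\[
\int_\R|q_\eta(x,x')|^2dx'\le\varrho,\qquad x\in\R,\ \eta\in\Delta.
\]
Let $G_1,\dots,G_n\in L^2(\R\times\Delta)$ be orthonormal, and let $\nu(x)$ be the dimension of the span of the rows $G_1(x,\cdot),\dots,G_n(x,\cdot)$. Then
\[
\sum_{i=1}^n\|\cQ G_i\|^2\le\varrho\int_\R\nu(x)\,dx.
\]
\end{lemma}

\pf Let $p_x(\eta,\eta')$ be the kernel of the orthogonal projection of $L^2(\Delta)$ onto the span of the rows at $x$. The Gram--Schmidt procedure shows that it is jointly measurable, and $\iint|p_x|^2=\nu(x)$. Applying these projections row by row defines an orthogonal projection $\cP$ on $L^2(\R\times\Delta)$ with $\cP G_i=G_i$. We have
\[
\cP\cQ G(x,\eta)=\int_\Delta\int_\R p_x(\eta,\eta')\,q_{\eta'}(x,x')\,G(x',\eta')\,dx'd\eta'.
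\]
Integrating the squared modulus of this kernel first in $x'$, we obtain
\[
\sum_{i=1}^n\|\cQ G_i\|^2\le\|\cQ\cP\|_{HS}^2=\|\cP\cQ\|_{HS}^2\le\varrho\int_\R\iint|p_x(\eta,\eta')|^2d\eta\,d\eta'\,dx=\varrho\int_\R\nu(x)\,dx.
\]
\pbox

\subsection{The cost of one layer}

Assume for now that $S$ and $\Sigma$ are finite unions of bounded boxes with sides parallel to the axes. Their sections
\[
S_x:=\{y:(x,y)\in S\}\subset\R^{d-1},\qquad\Sigma^\eta:=\{\xi:(\xi,\eta)\in\Sigma\}\subset\R
\]
then take finitely many values, so that everything constructed below is measurable. For $t\in\Z$ and $f\in L^2(S)$ put
\[
H_t:=\{\eta:|\Sigma^\eta|>2^{-t}\},\qquad\Sigma_t:=\Sigma\cap(\R\times H_t),\qquad E_t(f):=\int_{\R^d\setminus\Sigma_t}|\widehat f|^2.
\]
The quadratic forms $E_t$ decrease with $t$, and they are positive definite because $E_t(f)\ge(1-\lambda_1)\|f\|^2$.

\begin{proposition}\label{prop:layer}
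Let $t\in\Z$, $v>0$, and let $X\subset\R$ satisfy $4A\,2^{-t}|X|\le v$. If $V\subset L^2(S)$ is a finite-dimensional subspace on which $E_{t-1}\ge e^{17v}E_t$, then
\[
\dim V\le36\cdot2^{-t}\max(1,1/v)\int_{\R\setminus X}N(S_x,H_t;v)\,dx.
\]
\end{proposition}

\pf Let $\Delta:=H_t\setminus H_{t-1}$, so that $2^{-t}<|\Sigma^\eta|\le2^{1-t}$ for $\eta\in\Delta$. Norms of functions of $(x,\eta)$ are taken in $L^2(\R\times\Delta)$. Let $0\ne f\in V$, write $E:=E_t(f)>0$, and let $g(x,\eta)$ be the Fourier transform of $f$ in the variable $y$. We decompose $g$ in two ways.

\emph{Rows.} For almost every $x$ we have $f(x,\cdot)\in L^2(S_x)$. Let $\Pi_x$ be the projection in \eqref{eq:split} for the pair $(S_x,H_t)$. Let $g_1(x,\cdot)$ be the Fourier transform of $\Pi_xf(x,\cdot)$, and put $g_2:=g-g_1$. Integrating \eqref{eq:split} in $x$ and using Plancherel's formula in that variable, we get
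\begin{equation}\label{eq:g2}
\|g_2\|^2\le(e^v-1)\int_\R\int_{\R^{d-1}\setminus H_t}|g|^2\,d\eta\,dx\le(e^v-1)E.
\end{equation}

\emph{Columns.} For $\eta\in\Delta$ put $h_1(\cdot,\eta):=Q_{\Sigma^\eta}g(\cdot,\eta)$ and $h_2:=g-h_1$. The Fourier transform of the column $g(\cdot,\eta)$ is $\widehat f(\cdot,\eta)$. Hence
\begin{equation}\label{eq:h}
\|h_1\|^2=E_{t-1}(f)-E_t(f)\ge(e^{17v}-1)E,\qquad\|h_2\|^2\le E.
\end{equation}

\emph{The weight.} For $\eta\in\Delta$ let $w(\cdot,\eta)$ be the weight of Proposition~\ref{prop:flat} for the sets $X$ and $Y=\Sigma^\eta$. It does not depend on $f$. Since $2A|X||\Sigma^\eta|\le v$, the inequality \eqref{eq:equiv} gives
\begin{equation}\label{eq:col}
\int_\R|\psi|^2\le e^v\int_\R w(\cdot,\eta)|\psi|^2,\qquad\psi\in PW(\Sigma^\eta).
\end{equation}
Put $L:=\|\sqrt w\,h_1\|$. By \eqref{eq:h} and \eqref{eq:col},
\begin{equation}\label{eq:L}
L^2\ge e^{-v}(e^{17v}-1)E\ge(e^{16v}-1)E\ge16(e^v-1)E>0.
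\end{equation}

Let $\cQ$ project the column at $\eta$ orthogonally onto $\sqrt{w(\cdot,\eta)}\,PW(\Sigma^\eta)$. Then $\cQ$ fixes $\sqrt w\,h_1$. On the other hand, $h_2(\cdot,\eta)$ is orthogonal to every $\psi\in PW(\Sigma^\eta)$. For fixed $\eta$, the Cauchy--Schwarz inequality and \eqref{eq:col} therefore show that
\[
\left|\int_\R w\,h_2\overline\psi\right|^2=\left|\int_\R(1-w)h_2\overline\psi\right|^2
\le\int_\R|h_2|^2\int_\R(1-w)|\psi|^2\le(e^v-1)\int_\R|h_2|^2\int_\R w|\psi|^2.
\]
Taking the supremum over $\psi$ with $\int w|\psi|^2=1$ and integrating in $\eta$ gives
\begin{equation}\label{eq:h2}
\|\cQ(\sqrt w\,h_2)\|^2\le(e^v-1)E.
\end{equation}

\emph{The count.} Consider
\[
G:=\sqrt w\,g_1=\sqrt w\,h_1+\sqrt w\,h_2-\sqrt w\,g_2.
\]
By \eqref{eq:g2}, \eqref{eq:L} and \eqref{eq:h2}, both $\|g_2\|$ and $\|\cQ(\sqrt w\,h_2)\|$ are at most $L/4$. By \eqref{eq:h} and \eqref{eq:L}, $\|h_2\|\le L/(4\sqrt v)$. Consequently
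\[
\|\cQ G\|\ge\frac L2>0,\qquad\|G\|\le L+\frac L{4\sqrt v}+\frac L4\le\frac{3L}2\max(1,v^{-1/2}).
\]
So the linear map $f\mapsto G$ is injective on $V$, and on its image
\[
\|G\|^2\le9\max(1,1/v)\,\|\cQ G\|^2.
\]
The row $G(x,\cdot)$ vanishes for $x\in X$. For $x\notin X$ it lies in a space that does not depend on $f$ and has dimension at most $\operatorname{rank}\Pi_x=N(S_x,H_t;v)$. By \eqref{eq:kernel}, Lemma~\ref{lem:sieve} applies with $\varrho=2^{2-t}$. For an orthonormal basis $\{G_i\}$ of the image of $V$ it gives
\[
\dim V\le9\max(1,1/v)\sum_i\|\cQ G_i\|^2\le36\cdot2^{-t}\max(1,1/v)\int_{\R\setminus X}N(S_x,H_t;v)\,dx.
\]
\pbox

\subsection{Summation over the layers}

Integrating Proposition~\ref{prop:layer} in $v$ will lead to the quantities
\[
I_j(a,b):=\int_0^{4Aa}\min\big\{j,\ 36\,a\max(1,1/v)\,\cN_{d-1}(2b,v)\big\}\,dv,\qquad a,b\ge0,
\]
which vanish when $ab=0$. The following estimate is proved in the Appendix.

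\begin{lemma}\label{lem:integral}
Let $d\ge2$. If $d\ge3$, assume that \eqref{eq:main} holds in dimension $d-1$. Put $\omega(z):=\min(z,1/z)^{1/(d(d-1))}$. Then, for all $a,b>0$ and $j\ge1$,
\[
I_j(a,b)\le C_d\,j^{\frac12+\frac1d}\sqrt{ab}\,\Big(\omega\big(a/b\big)+\omega\big(a^{d-1}/b\big)\Big).
\]
\end{lemma}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $S,\Sigma\subset\R^d$ have finite measure. For every $j\ge1$,
\[
\sum_{i=1}^j\log\frac1{1-\lambda_i}\le C_d\,\big(|S||\Sigma|\big)^{\frac12}\,j^{\frac12+\frac1d}.
\]
\end{theorem}

\pf We use induction on $d$, so that the conclusion of Lemma~\ref{lem:integral} is available. For $d=2$ that lemma requires no hypothesis. We may assume $K>0$. The numbers $\sqrt{\lambda_i}$ are the singular values of $Q_\Sigma P_S$, and
\[
\|Q_\Sigma P_S-Q_{\Sigma'}P_{S'}\|\le\big(|\Sigma||S\triangle S'|\big)^{1/2}+\big(|\Sigma\triangle\Sigma'||S'|\big)^{1/2}.
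\]
Since $\lambda_1<1$, both sides of the asserted inequality are continuous under approximation of the sets in measure. We may therefore assume that $S$ and $\Sigma$ are finite unions of bounded boxes with sides parallel to the axes.

Let $\varphi_1,\dots,\varphi_j\in L^2(S)$ be orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_j$, and let $\mathbf E_t$ be the matrix of the form $E_t$ in this system. For all sufficiently negative $t$ the set $H_t$ is empty and $\mathbf E_t$ is the identity. For all sufficiently large $t$ we have $\mathbf E_t=\operatorname{diag}(1-\lambda_1,\dots,1-\lambda_j)$. The eigenvalues of $\mathbf E_t^{-1}\mathbf E_{t-1}$ are at least $1$. If $n_t(u)\le j$ is the number of those that exceed $e^u$, then
\begin{equation}\label{eq:telescope}
\sum_{i=1}^j\gamma_i=\sum_{t\in\Z}\log\det\big(\mathbf E_t^{-1}\mathbf E_{t-1}\big)=17\sum_{t\in\Z}\int_0^\infty n_t(17v)\,dv.
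\end{equation}
Diagonalizing the two forms simultaneously, we find a subspace of dimension $n_t(17v)$ on which $E_{t-1}\ge e^{17v}E_t$.

Next we split $S$ into layers as well. For $r,t\in\Z$ put
\[
X_r:=\{x:|S_x|>2^{-r}\},\qquad a_{rt}:=2^{-t}|X_r|,\qquad b_{rt}:=2^{-r}|H_t|.
\]
The sets $X_r$ increase with $r$, take finitely many values, and are empty for sufficiently negative $r$. Given $t$ and $v$, let $X$ be the largest of the sets $X_r$ with $4Aa_{rt}\le v$. Every $x\notin X$ with $|S_x|>0$ belongs to $X_r\setminus X_{r-1}$ for some $r$ with $4Aa_{rt}>v$, and then $|S_x||H_t|\le2b_{rt}$. Proposition~\ref{prop:layer} gives
\[
n_t(17v)\le\sum_{r:\ 4Aa_{rt}>v}36\,a_{rt}\max(1,1/v)\,\cN_{d-1}(2b_{rt},v).
\]
As $n_t\le j$, each summand may be replaced by its minimum with $j$. Inserting this in \eqref{eq:telescope} and applying Lemma~\ref{lem:integral}, we obtain
\begin{equation}\label{eq:sum}
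\sum_{i=1}^j\gamma_i\le17\sum_{r,t}I_j(a_{rt},b_{rt})\le C_d\,j^{\frac12+\frac1d}\sum_{r,t}\theta_{rt}\,\big(2^{-r}|X_r|\big)^{\frac12}\big(2^{-t}|H_t|\big)^{\frac12}.
\end{equation}
Here the sums run over the indices with $|X_r|>0$ and $|H_t|>0$, and
\[
\theta_{rt}:=\omega\big(a_{rt}/b_{rt}\big)+\omega\big(a_{rt}^{d-1}/b_{rt}\big).
\]

When $r$ increases by one, $b_{rt}$ is halved and $a_{rt}$ does not decrease. When $t$ increases by one, $a_{rt}$ is halved and $b_{rt}$ does not decrease. So both arguments of $\omega$ are at least doubled in the first case, and at least halved in the second. Summing geometric series shows that
\[
\sup_t\sum_r\theta_{rt}\le C_d,\qquad\sup_r\sum_t\theta_{rt}\le C_d.
\]
By Schur's test, the matrix $(\theta_{rt})$ has norm at most $C_d$ on $\ell^2$. Finally,
\[
\sum_r2^{-r}|X_r|=\int_\R\ \sum_{r:\ 2^{-r}<|S_x|}2^{-r}\,dx\le2|S|,
\]
and likewise $\sum_t2^{-t}|H_t|\le2|\Sigma|$. The last sum in \eqref{eq:sum} is therefore at most $C_dK^{1/2}$. \pbox

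\begin{corollary}\label{cor:ons}
Let $d\ge2$, let $S,\Sigma\subset\R^d$ have finite measure, and let $j\ge1$. There is a closed subspace of $L^2(\R^d)$, of codimension at most $j-1$, on which
\[
\|f\|^2\le3\exp\Big(C_dK^{\frac12}j^{\frac1d-\frac12}\Big)\left(\int_{\R^d\setminus S}|f|^2+\int_{\R^d\setminus\Sigma}|\widehat f|^2\right).
\]
Moreover, every orthonormal system $f_1,\dots,f_j$ in $L^2(\R^d)$ satisfies
\[
\sum_{i=1}^j\left(\int_{\R^d\setminus S}|f_i|^2+\int_{\R^d\setminus\Sigma}|\widehat{f_i}|^2\right)\ge\frac j6\exp\Big(-C_dK^{\frac12}j^{\frac1d-\frac12}\Big).
\]
\end{corollary}

\pf We may assume $K>0$. Write $\mathcal E(f):=\|(I-P_S)f\|^2+\|(I-Q_\Sigma)f\|^2$. If $f$ is orthogonal to $\varphi_1,\dots,\varphi_{l-1}$, then so is $P_Sf$, and
\[
\|P_Sf\|^2\le e^{\gamma_l}\|(I-Q_\Sigma)P_Sf\|^2\le2e^{\gamma_l}\mathcal E(f).
\]
Thus $\|f\|^2\le3e^{\gamma_l}\mathcal E(f)$. With $l=j$, the first assertion follows from \eqref{eq:main}.

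Now take $l=\lceil j/2\rceil$. The sum $\sum_i\mathcal E(f_i)$ is the same for all orthonormal bases of the span of $f_1,\dots,f_j$. We can choose such a basis with at least $j-l+1\ge j/2$ elements orthogonal to $\varphi_1,\dots,\varphi_{l-1}$. This proves \eqref{eq:ons}, and \eqref{eq:main} gives the second assertion. \pbox

\section{Optimal bounds in the mean}\label{sec:opt}

\subsection{Moments}

The following example, whose verification is in the Appendix, shows that Theorem~\ref{thm:main} is sharp when $j$ is a small fixed multiple of $K$. For $d=2$ it shows sharpness for all $j\le c_2K$.

\begin{proposition}\label{prop:cubes}
Let $d\ge1$. For every sufficiently large $K$ there are cubes $S,\Sigma\subset\R^d$ with $|S||\Sigma|=K$ and $\gamma_j\ge c_dK^{1/d}$ for all $j\le c_dK$.
\end{proposition}

\begin{theorem}\label{thm:moments}
Let $d\ge2$ and $1\le q<2d/(d-2)$, where the upper limit is $\infty$ for $d=2$. If $K=|S||\Sigma|\ge1$, then
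\[
\sum_{j\ge1}\left(\log\frac1{1-\lambda_j}\right)^q\le C_{d,q}\,K^{1+\frac qd}.
\]
For large $K$, cubes attain this bound up to a constant factor.
\end{theorem}

\pf If $j>2K$, then $\lambda_j\le K/j\le1/2$, so that $\gamma_j\le2\lambda_j\le1$. These indices contribute at most $2K$. Since $q(\frac12-\frac1d)<1$, the remaining ones contribute, by \eqref{eq:main}, at most
\[
C_d^q\,K^{\frac q2}\sum_{j\le2K}j^{-q(\frac12-\frac1d)}\le C_{d,q}\,K^{1+\frac qd}.
\]
The last assertion follows from Proposition~\ref{prop:cubes}. \pbox

\subsection{Determinantal point processes}

Let $\phi:\R^d\to[0,1]$ be integrable. The convolution kernel of the Fourier multiplier $\phi(D)$ defines a translation-invariant determinantal point process of intensity $\rho=\int\phi$, see \cite{Sos}. Let $\mathbf n(S)$ be the number of its points in $S$. Theorem~\ref{thm:main} bounds the cost of removing the last $j$ points from $S$.

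\begin{corollary}\label{cor:dpp}
Let $d\ge2$, and let $S\subset\R^d$ have finite measure with $m:=\rho|S|\ge1$. For every integer $1\le j\le2m$,
\[
\PP\big(\mathbf n(S)=0\ \big|\ \mathbf n(S)\le j\big)\ge\exp\Big(-C_d\,m^{\frac12}j^{\frac12+\frac1d}\Big).
\]
In particular, $\PP(\mathbf n(S)=0)\ge\exp(-C_d\,m^{1+1/d})$.
\end{corollary}

\pf Let $\mu_1\ge\mu_2\ge\dots$ be the eigenvalues of $P_S\phi(D)P_S$. They sum to $m$, and $\mathbf n(S)$ is distributed as a sum of independent Bernoulli variables with means $\mu_i$ \cite[Theorem~7]{HKPV}. Put $\Sigma:=\{\phi>1/2\}$. Then $|S||\Sigma|\le2m$ and $\phi\le\frac12(1+\chi_\Sigma)$. By the min--max principle,
\[
\delta_i:=-\log(1-\mu_i)\le\gamma_i(S,\Sigma)+\log2.
\]
For $0<z\le1$ we have
\[
\frac{\PP(\mathbf n(S)\le j)}{\PP(\mathbf n(S)=0)}\le\frac{z^{-j}\,\mathbb E\,z^{\mathbf n(S)}}{\PP(\mathbf n(S)=0)}=z^{-j}\prod_{i\ge1}\big(1+z\mu_ie^{\delta_i}\big).
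\]
Choose $z=e^{-\delta_j}j/(2m)$. The factors with $i>j$ have product at most $e^{j/2}$, while for $i\le j$ we have $z^{-1}+\mu_ie^{\delta_i}\le(4m/j)e^{\delta_i}$. The logarithm of the quotient is therefore at most
\[
\frac j2+j\log\frac{8m}j+\sum_{i=1}^j\gamma_i(S,\Sigma)\le C_d\,m^{\frac12}j^{\frac12+\frac1d},
\]
since the first two terms are $O(\sqrt{mj})$. For the last assertion take $j=\lfloor2m\rfloor$, and note that $\PP(\mathbf n(S)\le j)\ge1/2$ by Markov's inequality. \pbox

For $\phi=\chi_\Sigma$ the hole probability equals $\exp(-\sum_j\gamma_j)$, so the exponent $1+1/d$ is optimal by Proposition~\ref{prop:cubes}.

\subsection{Discussion of the first eigenvalue}

For $d\ge3$ the conjecture \eqref{eq:conj} would remove the factor $(K/j)^{1/2-1/d}$ from \eqref{eq:main}. Our argument does not do so, because it charges each layer separately. Consider the truncated hyperbolic regions
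\[
S=\big\{1\le x\le2^T,\ |y|^{d-1}\le1/x\big\},\qquad
\Sigma=\big\{1\le|\eta|^{d-1}\le2^T,\ |\xi|\le|\eta|^{1-d}\big\}.
\]
Here $K\asymp T^2$, and $a_{tt}\asymp b_{tt}\asymp1$ for about $T$ values of $t$. Each of them contributes a constant to the sum of the $I_1(a_{rt},b_{rt})$ in \eqref{eq:sum}, which is thus of order $K^{1/2}$ in every dimension. We do not claim that $\gamma_1$ is so large for these sets. To lower the exponent along these lines one would have to show that a single function cannot incur a fixed cost in each layer of a long sequence of small layers.

\section{Appendix}

\subsection{The Integral Estimate}

\noindent\textbf{Proof of Lemma~\ref{lem:integral}:} If $d=2$, then \eqref{eq:naz} shows that $\cN_1(2b,v)=0$ for $v\ge2Ab$. Hence
\[
I_j(a,b)\le4Aj\min(a,b)=4Aj\sqrt{ab}\;\omega(a/b).
\]

Let $d\ge3$, and put $\beta:=\frac12-\frac1d$ and $\beta':=\frac12-\frac1{d-1}$, so that $0\le\beta'<\beta<\frac12$. We use the inequality $\min(j,n)\le j^{1-\beta}n^\beta$, where $1-\beta=\frac12+\frac1d$, and split the integral at $v=1$.

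For $v\le1$, \eqref{eq:trace} gives $\cN_{d-1}(2b,v)\le4b/v$. Being an integer, $\cN_{d-1}(2b,v)$ vanishes if in addition $v>4b$. This range therefore contributes at most
\[
j^{1-\beta}\int_0^{4A\min(a,b)}\left(\frac{144\,ab}{v^2}\right)^\beta dv\le C_d\,j^{1-\beta}(ab)^\beta\min(a,b)^{\frac2d}\le C_d\,j^{1-\beta}\sqrt{ab}\;\omega(a/b),
\]
where we used $\min(a,b)^2=ab\min(a/b,b/a)$.

For $v>1$, \eqref{eq:trace} gives $\cN_{d-1}(2b,v)\le4b$. Moreover, if $n:=\cN_{d-1}(2b,v)\ge1$, then \eqref{eq:main} in dimension $d-1$ implies $v\le C_d\,b^{1/2}n^{-\beta'}$. Since $\frac12=\beta'+\frac1{d-1}$, the two bounds combine to
\[
\cN_{d-1}(2b,v)\le C_d\,b\;\Phi\big(v\,b^{-\frac1{d-1}}\big),\qquad
\Phi(s):=\begin{cases}\chi_{[0,C_3]}(s),&d=3,\\ \min\big(1,s^{-1/\beta'}\big),&d\ge4.\end{cases}
\]
The function $\Phi^\beta$ is bounded by $1$, and it is integrable on $(0,\infty)$ because $\beta>\beta'$. So this range contributes at most
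\[
C_d\,j^{1-\beta}(ab)^\beta\int_0^{4Aa}\Phi\big(v\,b^{-\frac1{d-1}}\big)^\beta dv\le C_d\,j^{1-\beta}(ab)^\beta\min\big(a,b^{\frac1{d-1}}\big).
\]
With $z:=a^{d-1}/b$ we have
\[
a=(ab)^{\frac1d}z^{\frac1d},\qquad b^{\frac1{d-1}}=(ab)^{\frac1d}z^{-\frac1{d(d-1)}}.
\]
The minimum is thus at most $(ab)^{1/d}\omega(z)$, and the lemma follows from $\beta+\frac1d=\frac12$. \pbox

\subsection{Cubes}

\noindent\textbf{Proof of Proposition~\ref{prop:cubes}:} Far more precise information on intervals is available \cite{Kul}, but a direct argument suffices here. For $n\ge1$ and $c\in\C^n$ let
\[
F(z):=(1-z^2)^n\sum_{l=0}^{n-1}c_le^{2\pi ilz},\qquad f:=F\,\chi_{[-1,1]}.
\]
Integration over $[-\frac12,\frac12]$ shows that $\|f\|^2\ge(3/4)^{2n}\|c\|_2^2$. Since $F$ vanishes to order $n$ at $\pm1$, the distributional derivative $f^{(n)}$ equals $F^{(n)}\chi_{[-1,1]}$. Cauchy's estimate on circles of radius one gives $|F^{(n)}|\le n!\,(5e^{2\pi})^n\sqrt n\,\|c\|_2$ on $[-1,1]$. Hence, for $B\ge10^4n$,
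\[
\int_{|\xi|>B}|\widehat f|^2\le\frac{\|f^{(n)}\|^2}{(2\pi B)^{2n}}\le2n\left(\frac43\cdot\frac{5e^{2\pi}}{2\pi\cdot10^4}\right)^{2n}\|f\|^2\le e^{-n}\|f\|^2.
\]
By the min--max principle, the pair $[-1,1]$, $[-B,B]$ has $\lambda_n\ge1-e^{-n}$.

Now take $B:=K^{1/d}/4$, $n:=\lfloor10^{-4}B\rfloor$, $S:=[-1,1]^d$ and $\Sigma:=[-B,B]^d$. The eigenvalues for this pair are products of one-dimensional ones. So $\lambda_{n^d}\ge1-de^{-n}$, that is, $\gamma_j\ge n-\log d$ for all $j\le n^d$. \pbox

\end{document}
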